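\documentclass{amsart}
\usepackage{amssymb}

\title{Total positivity, flows, and piecewise linear balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\M{\mathcal{M}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\BB{\mathcal{B}}
\def\tnn{\mathrm{tnn}}
\def\Sym{\mathrm{Sym}}
\def\Span{\mathrm{span}}
\def\Mes{\mathit{Meas}}

\begin{document}

\begin{abstract}
We prove that the cell decomposition of the totally nonnegative Grassmannian
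is regular in the piecewise linear category, and that the same is true for the
fixed locus of any group of its dihedral and duality symmetries and for the
compactified space of planar electrical networks. This settles the regularity
conjecture of Galashin and Pylyavskyy for the Ising model and its electrical
counterpart. We then study the inverse boundary problem for networks whose
weights may degenerate, and show that its solution sets are contractible
regular cell complexes. The same argument proves two conjectures of Davis,
Hersh, and Miller. The proofs do not use the Poincar\'e conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Postnikov~\cite{Pos} decomposed the {\it totally nonnegative Grassmannian\/}
$Gr_{kn}^\tnn$ into cells and parametrized each cell by the boundary
measurements of a planar network. He also solved the {\it inverse boundary
problem,} by describing all networks with given measurements. The cells form a
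CW-complex \cite[Theorem~3.5]{Pos}, \cite{PSW}, and he conjectured that this
complex is regular. Galashin, Karp, and Lam~\cite{GKL2} proved the conjecture,
for all partial flag varieties. Their method has since been extended to other
spaces by Bao--He~\cite{BH1} and He--Xie~\cite{HX}. It rests on shellability,
on a local product structure coming from Lie theory, and on the generalized
Poincar\'e conjecture, and it produces topological balls.

We strengthen the regularity theorem for $Gr_{kn}^\tnn$ in two directions at
once. The dihedral group acts on $Gr_{kn}^\tnn$, and for $n=2k$ so does
duality. Let $\Gamma$ be any group of such symmetries. We show that the
$\Gamma$-fixed parts of the cells form a regular CW-complex, and that the
closure of each of them is a {\it piecewise linear\/} ball in its semialgebraic
triangulation (Theorem~\ref{th:main}). For trivial $\Gamma$, the piecewise
linear statement is what goes beyond~\cite{GKL2}. For nontrivial $\Gamma$, even
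topological regularity appears to be new, except when the locus is itself the
nonnegative part of a flag variety, as is Karpman's Lagrangian
locus~\cite{Kar}. For instance, Fraser~\cite{Fra} decomposed the cyclic symmetry
loci into cells and showed that the whole locus is a ball; we obtain this for
every closed cell.

The fixed locus of duality is the nonnegative orthogonal Grassmannian.
Galashin and Pylyavskyy~\cite{GP} identified it with the compactified space of
boundary correlations of planar {\it Ising models,} and conjectured that it is
a regular CW-complex \cite[Conjecture~9.1]{GP}. This is a special case of our
theorem. The same was expected of Lam's compactification~\cite{Lam2} of the
space of planar {\it electrical networks\/}; see \cite[Section~9]{GP}. That
space is a ball~\cite{GKL1}, and its face poset is shellable by
Hersh--Kenyon~\cite{HK}. We prove that it is regular
(Theorem~\ref{th:electrical}). It follows that there is a cell-preserving
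homeomorphism between the Ising space and the electrical space, whose existence
was left open in \cite{GP} and~\cite{Gal}.

We then return to the inverse boundary problem. Postnikov, Speyer, and
Williams~\cite{PSW} compactified the space of weights on a plabic graph, and
extended the boundary measurement map to the compactification. We determine all
fibers of the extended map, for reduced and non-reduced graphs alike. Each fiber
is a contractible regular CW-complex, whose cells are labelled by the subgraphs
with a given matroid (Theorem~\ref{th:fibers}). Davis, Hersh, and
Miller~\cite{DHM} conjectured the analogous statement for products of Chevalley
generators, and we prove it in all finite types (Theorem~\ref{th:DHM}). A result
of the same kind for projections between flag varieties is due to
Bao--He~\cite{BH2}.

Our main tool is a criterion for regularity (Theorem~\ref{th:sweep}). It applies
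whenever every cell but one can be {\it swept\/} into a larger cell by a
one-parameter group. The plan of studying links, and then recognizing a ball
from its interior, comes from Fomin--Shapiro~\cite{FS} and~\cite{GKL2}. Our
induction imitates Deodhar's recursion for Richardson varieties~\cite{Deo}. The
new point is that a single flow is enough to carry out each step inside
piecewise linear topology, so that no product structure is needed. Flows that
push a whole space into its interior were used in \cite{GKL1, Lam3}; our flows
instead keep track of all the cells.

\medskip

Throughout, $[n]=\{1,\dots,n\}$, and PL stands for piecewise linear.
Semialgebraic maps are assumed to be continuous. We write $X\cong X'$ if $X$ and
$X'$ are semialgebraically homeomorphic. A {\it Nash\/} manifold or map is one
that is smooth and semialgebraic.

\section{Cells, symmetries, and networks}
\label{sec:statements}

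In this section we fix notation and state the main results.

\subsection{Cells}

Let $0<k<n$. A point $V\in Gr_{kn}$ is the row span of a $k\times n$-matrix with
columns $v_1,\dots,v_n$. We extend this sequence by $v_{i+n}=(-1)^{k-1}v_i$.
The maximal minors $\Delta_I$ form the {\it Pl\"ucker vector\/} of $V$ in the
space $\Lambda=\R^{\binom{[n]}{k}}$. We have $V\in Gr_{kn}^\tnn$ if this vector
can be chosen nonnegative, and we always make this choice. For such $V$, put
$$
f(i)=\min\{j\geq i\mid v_i\in\Span(v_{i+1},\dots,v_j)\}.
$$
This is a {\it bounded affine permutation\/}: a bijection $f:\Z\to\Z$ with
$f(i+n)=f(i)+n$ and $i\leq f(i)\leq i+n$, for which $f(i)-i$ has average $k$.
The points with a given $f$ form one of Postnikov's cells, which we denote by
$S_f$. They all have the same matroid $\M_f=\{I\mid\Delta_I>0\}$. The {\it
circular Bruhat order\/} $CB_{kn}$ is the order on the $f$'s by inclusion of the
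matroids $\M_f$. It is opposite to the affine Bruhat order; see \cite{KLS,
Lam1}. The {\it top cell\/} is open in $Gr_{kn}^\tnn$. It corresponds to
$f(i)=i+k$, which is the only increasing $f$.

\begin{definition}
A {\it cell decomposition\/} of a compact semialgebraic set $Y$ is a finite
partition of $Y$ into semialgebraic sets, called cells, each of which is
$\cong\R^d$ for some $d$. It is {\it PL regular\/} if the closure of each cell
is a union of cells and is $\cong$ a closed ball whose interior is that cell.
\end{definition}

A PL regular decomposition is a regular CW-complex. By the uniqueness of
semialgebraic triangulations (see Section~\ref{sec:balls}), every such
triangulation of a closed cell is a PL ball. Extending homeomorphisms over one
cell at a time by coning, we see that $Y$ is $\cong$ the order complex of its
closure poset, with closed cells going to the order complexes of principal
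ideals. Thus the poset determines $Y$ up to a cell-preserving semialgebraic
homeomorphism.

\subsection{Symmetries}

The dihedral group $D_n$ of order $2n$ acts on $[n]=\Z/n\Z$, and thus on
$k$-subsets. If $n=2k$, we also have the {\it duality\/}
$I\mapsto[n]\setminus I$. Let $\Sym_{kn}$ be $D_n\times\Z/2\Z$ if $n=2k$, and
$D_n$ otherwise. This group acts on $\Lambda$ by permuting the coordinates, and
it preserves $Gr_{kn}^\tnn$. Indeed, a rotation shifts the sequence $(v_i)$, a
reflection reverses it, and duality takes $V$ to its orthogonal complement with
the signs of alternate coordinates changed. Hence $\Sym_{kn}$ permutes the cells
and acts on $CB_{kn}$. A superscript $\Gamma$ will denote the fixed set of a
subgroup $\Gamma$.

\begin{theorem}
\label{th:main}
Let $\Gamma$ be any subgroup of $\Sym_{kn}$. The set $S_f^\Gamma$ is nonempty if
and only if $f\in CB_{kn}^\Gamma$. These sets form a PL regular cell
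decomposition of $(Gr_{kn}^\tnn)^\Gamma$ with closure poset $CB_{kn}^\Gamma$.
In particular, the closure of every cell of $Gr_{kn}^\tnn$ is a PL ball.
\end{theorem}

The proof is completed in Section~\ref{sec:symmetric}.

\begin{example}
In $Gr_{24}^\tnn$, the fixed locus of the half-turn is given by
$\Delta_{12}=\Delta_{34}$, $\Delta_{23}=\Delta_{14}$, and
$\Delta_{13}\Delta_{24}=\Delta_{12}^2+\Delta_{23}^2$. It is a bigon. The fixed
locus of duality is the arc $\Delta_{13}=\Delta_{24}$ in this bigon, and it
joins the two sides.
\end{example}

\subsection{Electrical networks}

For a perfect matching $\tau$ of $[2n]$, viewed as an involution, let $g_\tau$
be the affine permutation with $g_\tau(i)\equiv\tau(i)\pmod{2n}$ and
$i<g_\tau(i)<i+2n$. Let $f_\tau(i)=g_\tau(i)-1$. For $n\geq2$, Lam~\cite{Lam2}
compactified the space of response matrices of planar electrical networks with
$n$ boundary nodes to a subset $\EE_n\subset Gr_{n-1,2n}^\tnn$. It is the union
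of the cells $\EE_\tau=\EE_n\cap S_{f_\tau}$.

\begin{theorem}
\label{th:electrical}
The cells $\EE_\tau$ form a PL regular cell decomposition of $\EE_n$.
\end{theorem}

\begin{corollary}
\label{cor:ising}
There is a cell-preserving semialgebraic homeomorphism between $\EE_n$ and the
Ising space $OG^\tnn_{n,2n}$, that is, the fixed locus of duality in
$Gr_{n,2n}^\tnn$.
\end{corollary}

Both claims are proved in Section~\ref{sec:electrical}.

\subsection{Degenerate networks}
\label{ssec:degenerate}

Let $G$ be a perfectly orientable plabic graph. We may take it to be bipartite,
with white boundary vertices. A {\it matching\/} of $G$ is a set $P$ of edges
that covers each internal vertex exactly once. Let $I_P$ be the set of boundary
vertices it covers. For positive edge weights $x_e$, put
$\xi_P=\prod_{e\in P}x_e$. The boundary measurement map $\Mes_G$ is then given
by
\begin{equation}
\label{eq:meas}
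\Delta_I=\sum_{P\,:\,I_P=I}\xi_P ;
\end{equation}
see \cite{PSW, Lam1}. Its image is a cell $S_G$, with matroid $\M_G=\{I_P\}$.

Let $X_G$ be the closure of the set of all points $(\xi_P)_P$ in projective
space. We use the following facts from \cite{PSW}. The space $X_G$ is the
disjoint union of strata $X_K^\circ$, one for each subgraph $K\subseteq G$ that
is a union of matchings. The stratum $X_K^\circ$ is the space of positive
weights on $K$ modulo gauge transformations. Its closure is
$X_K=\bigcup_{K'\subseteq K}X_{K'}^\circ$. The algebraic moment
map~\cite{Sot} is a semialgebraic homeomorphism from $X_G$ onto a polytope, and
it takes the strata to the open faces. Formula~\eqref{eq:meas} defines a
surjection
$$
\mu_G:X_G\to\overline{S_G},
$$
whose restriction to $X_K^\circ$ is $\Mes_K$.

\begin{theorem}
\label{th:fibers}
For every $V\in\overline{S_G}$, the fiber $\mu_G^{-1}(V)$ is contractible. Its
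intersections with the strata form a PL regular cell decomposition. The cells
correspond to the subgraphs $K$ with $V\in S_K$, ordered by inclusion, and have
dimensions $\dim X_K-\dim S_K$. In particular, for $V\in S_G$ the fiber is a PL
ball.
\end{theorem}

We prove this in Section~\ref{sec:fibers}.

\section{How to recognize a ball}
\label{sec:balls}

In this section we prove three lemmas of semialgebraic topology. They are based
on the following known theorems.

\smallskip
\noindent{\sc Triangulation} \cite{Shi1}. Given a compact semialgebraic set,
finitely many semialgebraic subsets, and a semialgebraic function $r$, there is
a semialgebraic triangulation in which the subsets are unions of open simplices
and $r$ is affine on each simplex. If $r\geq0$, then $\{r\leq\epsilon\}$ is a
regular neighborhood of $r^{-1}(0)$ for small $\epsilon>0$.

\smallskip
\noindent{\sc Uniqueness} \cite{SY, Shi2}. Compact polyhedra, or pairs of
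compact polyhedra, that are semialgebraically homeomorphic are PL homeomorphic.
Hence the link of a point is well defined up to PL homeomorphism, and depends
only on a semialgebraic neighborhood of the point.

\smallskip
\noindent{\sc Hardt's theorem} \cite[Theorem~9.3.2]{BCR}. A semialgebraic map to
$\R^a$ is semialgebraically locally trivial, compatibly with finitely many given
semialgebraic subsets, over the complement of a closed semialgebraic set of
dimension $<a$. We call the points of this complement {\it generic.}

\smallskip
We also use these facts of PL topology \cite[Chapter~3]{RS}. A regular
neighborhood of the boundary of a compact manifold is a collar. A regular
neighborhood of a point or an arc in a manifold is a ball. The closure of the
complement of an $m$-ball in an $m$-sphere is an $m$-ball. Consequently, if two
$m$-balls have $(m-1)$-balls chosen in their boundaries, then any PL
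homeomorphism between the smaller balls extends to the larger ones.

\begin{definition}
A {\it pair\/} $(Z,Z^\circ)$ consists of a locally compact semialgebraic set $Z$
and a semialgebraic subset $Z^\circ$. A point $p\in Z$ is {\it regular\/} if it
has a neighborhood in which the pair is $\cong(\R^d,\R^d)$ or
$\cong(\R^d\times[0,\infty),\,\R^d\times(0,\infty))$, for some $d$. Otherwise it
is {\it singular.}
\end{definition}

Equivalently, $p$ is regular if, near $p$, a triangulation of $Z$ is a PL
manifold with interior $Z^\circ$. In a triangulation compatible with $Z^\circ$,
regularity is constant along open simplices. So the singular set is closed and
semialgebraic.

\begin{lemma}
\label{lem:slice}
Let $(Z,Z^\circ)$ be a pair.
\begin{enumerate}
\item A point $p$ is regular if and only if $(p,0)$ is regular for
$(Z\times\R^a,Z^\circ\times\R^a)$. In this case $(p,0)$ is also regular for
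$(Z\times[0,\infty),Z^\circ\times(0,\infty))$.
\item Let $\rho:Z\to\R^a$ be semialgebraic and let $b$ be generic. A point of
$\rho^{-1}(b)$ is regular for $(Z,Z^\circ)$ if and only if it is regular for
$(\rho^{-1}(b),Z^\circ\cap\rho^{-1}(b))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(p,0)$ is regular for the product with $\R^a$. The link of $p$ in
$Z$ is the link of an $a$-simplex in a PL manifold, so it is a PL sphere or
ball. Thus $Z$ is a PL manifold near $p$. Its interior is $Z^\circ$, because the
interior of a product is the product of the interiors. The other claims in (1)
are clear. Part (2) follows from (1) and Hardt's theorem.
\end{proof}

\begin{lemma}
\label{lem:ball}
If $Z$ is compact, all its points are regular, and $Z^\circ\cong\R^d$, then $Z$
is $\cong$ a closed ball with interior $Z^\circ$.
\end{lemma}

\begin{proof}
Identify $Z^\circ$ with $\R^d$. Put $r(x)=1/(1+|x|)$ on $Z^\circ$ and $r=0$ on
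$\partial Z$. This is a semialgebraic function, and we triangulate it. For small
$\epsilon$, the set $\{r\leq\epsilon\}$ is a collar of $\partial Z$. Hence
$Z\cong\{r\geq\epsilon\}$, and the latter set is a round ball in $\R^d$.
\end{proof}

\begin{lemma}
\label{lem:link}
Let $Z$ be compact, and let $r:Z\to[0,\infty)$ be semialgebraic. Suppose that
$A=r^{-1}(0)$ is disjoint from $Z^\circ$, and is either a point $p$ or a closed
arc with endpoint $p$. Suppose that all points other than $p$ in some
neighborhood of $A$ are regular. Then $p$ is regular if and only if, for all
small $\epsilon>0$, the set $Z^\circ\cap r^{-1}(\epsilon)$ is $\cong$ a
Euclidean space.
\end{lemma}

\begin{proof}
Triangulate $Z$ compatibly with $r$ and $Z^\circ$, with $p$ as a vertex. Let
$\beta$ be the barycentric coordinate of $p$. The set $\{\beta\geq1/2\}$ is the
cone with apex $p$ over the link $L=\{\beta=1/2\}$. Let $W=r^{-1}(\epsilon)$,
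with $\epsilon$ small. Near $L$ and near $W$, the pair $(Z,Z^\circ)$ is a
product with an interval. By Lemma~\ref{lem:slice}, $L$ and $W$ are compact PL
manifolds with interiors $L\cap Z^\circ$ and $W\cap Z^\circ$. The point $p$ is
regular if and only if $L$ is a ball. By Lemma~\ref{lem:ball}, $W$ is a ball if
and only if $W\cap Z^\circ$ is $\cong$ a Euclidean space. So it suffices to show
that $W\cong L$.

Radial projection from $p$ identifies $W\cap\{\beta\geq1/2\}$ with
$L'=L\cap\{r\geq\epsilon\}$, and it is the identity on $F=L\cap W$. If
$A=\{p\}$, this is already a homeomorphism $W\cong L$.

Suppose that $A$ is an arc. It meets $L$ in a single point, which lies on
$\partial L$. Let $m$ be the dimension of $L$ at this point. Then
$D=L\cap\{r\leq\epsilon\}$ is an $m$-ball, and $F$ is an $(m-1)$-ball in
$\partial D$. The set $Z'=\{\beta\leq1/2\}$ is a PL $(m+1)$-manifold near the
arc $A'=A\cap Z'$, and $A'\subset\partial Z'$. The regular neighborhood
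$N=Z'\cap\{r\leq\epsilon\}$ of $A'$ is an $(m+1)$-ball. It meets $\partial Z'$
in a regular neighborhood of $A'$ in $\partial Z'$, which is an $m$-ball. The
closure of the rest of $\partial N$ is $D'=W\cap Z'$, so $D'$ is an $m$-ball.
We have $F\subset\partial D'$, because $F\subset\partial Z'$. Therefore the
identity of $F$ extends to a PL homeomorphism $D'\to D$, and
$$
W\cong L'\cup_F D'\cong L'\cup_F D=L. \qedhere
$$
\end{proof}

\section{Sweeping cells}
\label{sec:sweeping}

In this section we prove the criterion for regularity.
\medskip

Let $Y$ be a compact semialgebraic subset of a Nash manifold, with a cell
decomposition $Y=\bigsqcup_fC_f$. Write $Y_f=\overline{C_f}$ and
$d(f)=\dim C_f$. We do not assume that $Y_f$ is a union of cells.

\begin{definition}
A {\it flow\/} is an action $\varphi_t$ of $\R$ on the ambient manifold that is
Nash either in the parameter $t$, or in the parameter $e^{\lambda t}$ for some
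$\lambda>0$. A point $y\in Y$ is {\it initial\/} if $\varphi_t(y)\notin Y$ for
all $t<0$. The flow is {\it adapted\/} if the following conditions hold.
\begin{enumerate}
\item $\varphi_t(Y)\subseteq Y$ for $t\geq0$.
\item The set of initial points is a union of cells, called {\it initial cells.}
\item For each initial cell $C_f$, the set $\bigcup_{t>0}\varphi_t(C_f)$ is a
cell. We denote it by $C_{f^+}$.
\end{enumerate}
\end{definition}

An orbit contains at most one initial point, and the orbit of an initial point
is not periodic. So $(t,y)\mapsto\varphi_t(y)$ is a bijection
$(0,\infty)\times C_f\to C_{f^+}$. Hence $d(f^+)=d(f)+1$, the map
$f\mapsto f^+$ is injective, and $C_{f^+}$ is not initial. Also,
$\varphi_t(Y_f)\subseteq Y_{f^+}$ for $t\geq0$.

\begin{theorem}
\label{th:sweep}
Suppose that one cell is open in $Y$, and that each of the other cells is
initial for some adapted flow. Then the decomposition is PL regular.
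\end{theorem}

We work in the following local coordinates. Fix an adapted flow and an initial
point $p$. The velocity of the flow at $p$ is nonzero. Take a small closed ball
$O$ around $p$ in a transversal Nash hypersurface, and move it by the flow. This
identifies a neighborhood of $p$ semialgebraically with a {\it box\/}
$\BB=O\times[t_0,t_1]$, in which the flow moves points up along the vertical
segments. Let $\pi:\BB\to O$ be the projection, and let $t$ be the height.
Since $p$ is initial and $Y$ is closed, we can shrink $O$ so that the bottom
$O\times\{t_0\}$ misses $Y$. The box then has the following property.

\smallskip
\noindent$(*)$ {\it If a vertical segment meets $Y$, then its lowest point in
$Y$ lies in an initial cell $C_h$, and all points above that point lie in
$C_{h^+}$.}

\begin{lemma}
\label{lem:lift}
Let $p$ be an initial point and $C_h$ an initial cell. Then $p\in Y_{h^+}$ if
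and only if $p\in Y_h$.
\end{lemma}

\begin{proof}
We already know that $Y_h\subseteq Y_{h^+}$. Suppose that $p$ is a limit of
points of $C_{h^+}$. By $(*)$, each of them lies above a point of $C_h\cap\BB$.
These points accumulate at some $z\in Y_h$ on the vertical segment of $p$, with
$t(z)\leq t(p)$. Since $p$ is initial, $z=p$.
\end{proof}

From now on, we assume the hypotheses of Theorem~\ref{th:sweep}.

\begin{lemma}
\label{lem:frontier}
If $Y_f$ meets $C_g$, then $C_g\subseteq Y_f$.
\end{lemma}

\begin{proof}
The claim is clear if $C_g$ is open in $Y$. For the other cells we use downward
induction on $d(g)$. Choose a flow for which $C_g$ is initial, and let
$p\in C_g\cap Y_f$. By $(*)$, we have $f=h$ or $f=h^+$ for an initial cell
$C_h$. In both cases $p\in Y_h$, by Lemma~\ref{lem:lift}. Hence
$\varphi_1(p)\in C_{g^+}\cap Y_{h^+}$, and $C_{g^+}\subseteq Y_{h^+}$ by
induction. Taking closures gives $C_g\subseteq Y_{h^+}$. By
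Lemma~\ref{lem:lift} again, $C_g\subseteq Y_h\subseteq Y_f$.
\end{proof}

Write $g\leq f$ if $C_g\subseteq Y_f$. If $g<f$, then $d(g)<d(f)$, because the
frontier of a semialgebraic set has smaller dimension than the set. In
particular, $C_f$ is open in $Y_f$, and $Y_h\cap C_{h^+}=\emptyset$ for each
initial cell $C_h$.

\begin{lemma}
\label{lem:regular}
For $g\leq f$, all points of $C_g$ are regular for $(Y_f,C_f)$.
\end{lemma}

\begin{proof}
We use induction on $d(f)-d(g)$ and, for a fixed difference, downward induction
on $d(g)$. The case $g=f$ is clear. Let $g<f$. Then $C_g$ is not open in $Y$, so
it is initial for some adapted flow. Suppose that $C_g$ contains a singular
point of $(Y_f,C_f)$. Take a box $\BB$ around this point, so small that it meets
only cells $C_h$ with $h\geq g$. Let $\Sigma$ be the set of singular points of
$(Y_f,C_f)$ in the interior of $\BB$. By induction, $\Sigma\subseteq C_g$.

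We first reduce to an isolated singular point. Let $a=\dim\Sigma$. The map $\pi$
is injective on $\Sigma$, so there is a coordinate projection $\rho:O\to\R^a$
for which $\rho\pi(\Sigma)$ has nonempty interior. Choose a generic $b$ in this
interior, and intersect the box and all the sets $Y_h$, $C_h$ with
$(\rho\pi)^{-1}(b)$. We keep the same names for these slices. Property $(*)$
still holds, since the slices are unions of vertical segments of the original
sets. By Lemma~\ref{lem:slice}, slicing does not change which points in the
interior of the box are regular for any pair $(Y_h,C_h)$. The set $\Sigma$ is
now finite and nonempty. After shrinking $O$ and translating the coordinates, we
may assume that $\Sigma=\{p\}$, where $p=(0,0)$ is an interior point of the box.
We will get a contradiction by showing that $p$ is regular. By $(*)$, there are
two cases.

\smallskip
I. {\it We have $f=h^+$ for an initial cell $C_h$.} Then $g\leq h$, by
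Lemma~\ref{lem:lift}, and $p$ is regular for $(Y_h,C_h)$ by induction. Put
\begin{align*}
X&=\{(z,s)\mid z\in Y_h\cap\BB,\ t(z)\leq s\leq t_1\},\\
X^\circ&=\{(z,s)\in X\mid z\in C_h,\ t(z)<s\}.
\end{align*}
By Lemma~\ref{lem:slice}(1), the point $(p,0)$ is regular for $(X,X^\circ)$.
Consider the map $\psi:X\to Y_f\cap\BB$ given by $\psi(z,s)=(\pi(z),s)$. By
$(*)$ and the fact that $Y_h\cap C_f=\emptyset$, we have
$\psi^{-1}(C_f)=X^\circ$, and $\psi$ maps $X^\circ$ bijectively onto
$C_f\cap\BB$. This bijection is proper, because $X$ is compact, so it is a
homeomorphism. Since $p$ is initial, $\psi^{-1}(p)=\{(p,0)\}$.

Let $r$ be the distance to $p$ in $\BB$. Lemma~\ref{lem:link}, applied to $X$
and $r\circ\psi$, shows that $X^\circ\cap(r\circ\psi)^{-1}(\epsilon)$ is $\cong$
a Euclidean space for small $\epsilon$. Hence so is $C_f\cap r^{-1}(\epsilon)$.
Applying Lemma~\ref{lem:link} to $Y_f\cap\BB$ and $r$, we find that $p$ is
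regular.

\smallskip
II. {\it The cell $C_f$ is initial.} Then $g^+<f^+$. Choose $\delta\in(0,t_1)$
that is a generic value of the height for both $(Y_f,C_f)$ and
$(Y_{f^+},C_{f^+})$. The point $q=(0,\delta)$ lies in $C_{g^+}$. We have
$d(f^+)-d(g^+)=d(f)-d(g)$ and $d(g^+)>d(g)$, so $q$ is regular for
$(Y_{f^+},C_{f^+})$ by induction. By Lemma~\ref{lem:slice}(2), it is regular for
the slice $t=\delta$ of this pair. Put $r(z)=|\pi(z)|$. By Lemma~\ref{lem:link},
the set
$$
Q_\epsilon=C_{f^+}\cap\{t=\delta,\ r=\epsilon\}
$$
is $\cong$ a Euclidean space for small $\epsilon$. Now put
$$
Z=Y_f\cap\BB\cap\{t\leq\delta\},\qquad Z^\circ=C_f\cap\BB\cap\{t<\delta\}.
$$
Consider the vertical projection from $Z$ to the level $t=\delta$. By $(*)$ and
the fact that $Y_f\cap C_{f^+}=\emptyset$, the preimage of $Q_\epsilon$ is
$Z^\circ\cap r^{-1}(\epsilon)$, and it is mapped bijectively onto $Q_\epsilon$.
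As $Z$ is compact, we get $Z^\circ\cap r^{-1}(\epsilon)\cong Q_\epsilon$.

All points above $p$ lie in $C_{g^+}$. By Lemma~\ref{lem:frontier}, the zero set
$A$ of $r$ on $Z$ is therefore either $\{p\}$ or the segment $[p,q]$. It misses
$Z^\circ$, because $f\neq g$ and $f\neq g^+$. All points of $Z$ near $A$, other
than $p$, are regular for $(Z,Z^\circ)$. Below the level $\delta$, this holds
because $\Sigma=\{p\}$. On that level it follows from Lemma~\ref{lem:slice},
because there $(Z,Z^\circ)$ is locally the product of a generic slice of
$(Y_f,C_f)$ with a half-line. By Lemma~\ref{lem:link}, the point $p$ is regular
for $(Z,Z^\circ)$, and this pair coincides with $(Y_f,C_f)$ near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sweep}]
Each $Y_f$ is a union of cells by Lemma~\ref{lem:frontier}. It is a closed ball
with interior $C_f$ by Lemmas~\ref{lem:regular} and~\ref{lem:ball}.
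\end{proof}

\section{Bridge flows}
\label{sec:bridges}

In this section we construct adapted flows on linear sections of
$Gr_{kn}^\tnn$.
\medskip

For $i\in\Z/n\Z$, let $E_i$ be the operator on $\Lambda$ that sends the basis
vector labelled $I$ to the one labelled $(I\setminus\{i\})\cup\{i+1\}$ if
$i\in I$ and $i+1\notin I$, and to zero otherwise. Let $F_i$ be its transpose.
We call these operators {\it generators,} and also regard them as moves on
subsets. The operator $1+tE_i$ adds $tv_i$ to the column $v_{i+1}$, and $1+tF_i$
adds $tv_{i+1}$ to $v_i$. On networks, they attach a bridge between the boundary
vertices $i$ and $i+1$. The generators come from $\mathfrak{gl}_n$, so the
exponential of any sum of them preserves $Gr_{kn}$.

Say that $E_i$ is a {\it descent\/} of $f$ if $f(i)>f(i+1)$, and that $F_i$ is a
descent of $f$ if $f^{-1}(i)>f^{-1}(i+1)$. Let $s_i$ be the simple affine
transposition of $i$ and $i+1$. We use the standard description of the effect of
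a bridge; see \cite[Section~7]{Lam1}.

\begin{lemma}
\label{lem:bridge}
Let $V\in S_f$ and $t>0$. Then $(1+tE_i)V$ lies in $S_{fs_i}$ if $E_i$ is a
descent of $f$, and in $S_f$ otherwise. Similarly, $(1+tF_i)V$ lies in
$S_{s_if}$ if $F_i$ is a descent of $f$, and in $S_f$ otherwise.
\end{lemma}

Thus a generator is a descent of $f$ exactly when $\M_f$ is not closed under the
corresponding move.

For a set $J$ of generators, let $T_J$ be their sum, and put
$J_E=\{i\mid E_i\in J\}$ and $J_F=\{i\mid F_i\in J\}$. The matrix $T_J$ has
nonnegative entries. So, for $V\in S_f$ and $t>0$, the point $\exp(tT_J)V$ is
totally nonnegative, and its matroid is the closure of $\M_f$ under the moves in
$J$. Denote this matroid by $\M_{f^+}$. The same closure is reached by attaching
bridges from $J$ one at a time. By Lemma~\ref{lem:bridge},
\begin{equation}
\label{eq:coset}
f^+\in\langle s_i\mid i\in J_F\rangle\,f\,\langle s_i\mid i\in J_E\rangle .
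\end{equation}

\begin{definition}
Join $i$ to $i+1$ for each $i\in J_E$, and call the resulting connected
components with more than one element the {\it blocks.} A nonempty set $J$ is
{\it admissible\/} if $J_E$ and $J_F$ are proper subsets of $\Z/n\Z$, and one of
the following holds:
\begin{enumerate}
\item[(a)] $J_E\cap J_F=\emptyset$;
\item[(b)] $J_E=J_F$, and the blocks all have size $2$ or all have size $3$.
\end{enumerate}
\end{definition}

In case (a), the directed graph on $\Z/n\Z$ with edges $i\to i+1$ for $i\in J_E$
and $i+1\to i$ for $i\in J_F$ is acyclic. So $T_J$ is nilpotent, and
$\exp(tT_J)$ is polynomial in $t$. In case (b), the matrix $T_J$ is symmetric.
The adjacency matrix of a block has eigenvalues $\pm1$, or $0$ and $\pm\sqrt2$.
So the eigenvalues of $T_J$ lie in $\lambda\Z$, where $\lambda=1$ or
$\lambda=\sqrt2$, and $\exp(tT_J)$ is a Laurent polynomial in $e^{\lambda t}$.
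In both cases $\exp(tT_J)$ is a flow on $Gr_{kn}$.

Let $H\subseteq\Lambda$ be a linear subspace. Put $Y=Gr_{kn}^\tnn\cap\PP(H)$ and
$C_f=Y\cap S_f$, where we consider only those $f$ for which $C_f$ is nonempty.
Call an admissible set $J$ {\it compatible\/} with $H$ if $T_JH\subseteq H$ and,
for each such $f$, either all or none of the elements of $J$ are descents
of~$f$.

\begin{proposition}
\label{prop:adapted}
If $J$ is compatible with $H$, then the flow $\exp(tT_J)$ is adapted to the
partition $Y=\bigsqcup C_f$. The initial sets $C_f$ are those for which $J$
consists of descents of $f$.
\end{proposition}

\begin{proof}
The flow maps $Y$ into itself for $t\geq0$. If $J$ consists of descents of $f$,
then $\M_f$ is not closed under $J$. So no point of $C_f$ comes from $Y$ by
flowing for positive time, and all points of $C_f$ are initial. Otherwise $\M_f$
is closed under $J$, and the coordinate subspace spanned by $\M_f$ is
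$T_J$-invariant. Then each point of $C_f$ stays in $C_f$ for a short negative
time, and is not initial.

Let $C_h$ be initial. The flow takes $C_h$ into $C_{h^+}$, and we must show that
it reaches every $V\in C_{h^+}$. Suppose first that the backward orbit of $V$
leaves $Y$. Its last point in $Y$ is initial, so it lies in some $C_{h'}$ with
$(h')^+=h^+$. By~\eqref{eq:coset}, $h$ and $h'$ lie in the same double coset of
two finite parabolic subgroups. All elements of $J$ are descents of both, so
each of them is the longest element of this double coset. Hence $h'=h$, as
required.

It remains to show that the backward orbit cannot stay in $Y$. If it does, then
the Pl\"ucker vector $w$ of $V$ satisfies, by continuity,
\begin{equation}
\label{eq:forever}
\exp(-tT_J)\,w\geq0\quad\text{for all }t\geq0 .
\end{equation}

In case (a), we have $T_Jw\neq0$, because $\M_h\subseteq\M_{h^+}$ contains a
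subset that admits a move from $J$. Let $m\geq1$ be maximal with $T_J^mw\neq0$.
Multiplying~\eqref{eq:forever} by $T_J^{m-1}$ gives
$T_J^{m-1}w-t\,T_J^mw\geq0$ for all $t\geq0$. This is impossible, since
$T_J^mw$ is nonnegative and nonzero.

In case (b), rotate the labels so that one block is $B=[m]$, where
$m\in\{2,3\}$. We claim that, for points of $S_h$,
\begin{equation}
\label{eq:ranks}
v_1,\dots,v_m\text{ are independent, and }v_{m+1},\dots,v_n\text{ span }\R^k .
\end{equation}
Both $h$ and $h^{-1}$ are decreasing on $B$. If $v_1,\dots,v_m$ are dependent,
then $h(c)\leq m$ for some $c\in B$. Hence $h(m)=m$, and
$h^{-1}(m-1)<m=h^{-1}(m)$, a contradiction. If $v_{m+1},\dots,v_n$ do not span,
take the largest $c\in B$ such that $v_c$ is outside their span. Then
$h(c)\geq n+1$. Hence $h(1)=n+1$, and $h^{-1}(n+1)=1<h^{-1}(n+2)$, again a
contradiction. This proves~\eqref{eq:ranks}. The flow acts by invertible column
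operations within the blocks, so it preserves~\eqref{eq:ranks}. These conditions
depend only on the matroid, so they hold on all of $S_{h^+}$, and in particular
for~$V$.

Now split the $k$-subsets into classes connected by the moves in $J$. A class is
specified by the part of the subset outside the blocks and by the sizes of its
intersections with the blocks. On each class, $T_J$ is symmetric, nonnegative,
and irreducible, so it has a positive Perron eigenvector. By~\eqref{eq:forever},
the restriction of $w$ to the class is a multiple of this eigenvector. Indeed,
otherwise the component of $w$ with the smallest eigenvalue would dominate as
$t\to\infty$, and this component has a negative entry because it is orthogonal
to the Perron vector. On a class, $T_J$ is a sum of operators acting on separate
tensor factors, one for each block, so its Perron vector is the tensor product
of theirs. It follows that the vectors
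$$
(\Delta_{\{b\}\cup I})_{b\in B}=(\det(v_b,v_I))_{b\in B},\qquad
I\subseteq[n]\setminus B,\quad|I|=k-1,
$$
are all multiples of one vector in $\R^m$. But by~\eqref{eq:ranks}, the
functionals $\det(\,\cdot\,,v_I)$ span the dual of $\R^k$, and these vectors
span $\R^m$. Since $m\geq2$, this is a contradiction.
\end{proof}

\begin{corollary}
\label{cor:section}
Suppose that $Y$ meets the top cell, and that each $C_f$ is $\cong$ a Euclidean
space. Suppose that, for each $C_g$ outside the top cell, some set of descents
of $g$ is admissible and compatible with $H$. Then the $C_f$ form a PL regular
cell decomposition of $Y$, whose closure order is induced from $CB_{kn}$.
\end{corollary}

\begin{proof}
PL regularity follows from Proposition~\ref{prop:adapted} and
Theorem~\ref{th:sweep}. Clearly, $C_g\subseteq Y_f$ implies
$\M_g\subseteq\M_f$. We prove the converse by downward induction on $|\M_g|$.
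Let $\M_g\subsetneq\M_f$, and choose a compatible set $J$ of descents of $g$.
Then $\M_g\subsetneq\M_{g^+}\subseteq\M_{f^+}$. By induction
$C_{g^+}\subseteq Y_{f^+}$, and so $C_g\subseteq Y_{f^+}$. Either $f^+=f$, or
$C_f$ is initial and Lemma~\ref{lem:lift} applies. In both cases
$C_g\subseteq Y_f$.
\end{proof}

\section{Symmetric cells}
\label{sec:symmetric}

In this section we prove Theorem~\ref{th:main}. We first check that the sets
$S_f^\Gamma$ are cells. For various groups $\Gamma$ this was done by removing
symmetric bridges; see \cite{Kar, GP, Fra} and Tessler's equivariant
reduction~\cite{Tes}. We treat all $\Gamma$ at once, using the familiar
convexity of the logarithm of a polynomial with positive coefficients
(cf.~\cite{AHL}).

\begin{lemma}
\label{lem:cell}
If $f\in CB_{kn}^\Gamma$, then $S_f^\Gamma\cong\R^d$ for some $d\geq0$.
\end{lemma}

\begin{proof}
For $\sigma\in D_n$, let $I_\sigma$ be the lexicographically minimal base of
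$\M_f$ for the order $\sigma(1)<\dots<\sigma(n)$. These are the members of the
Grassmann necklace and of the reverse necklace. Define a function on $S_f$ by
$$
\Phi=\log\sum_I\Delta_I-\frac1{2n}\sum_{\sigma\in D_n}\log\Delta_{I_\sigma}.
$$
Complementation takes the minimal base of a matroid to the minimal base of the
dual matroid for the reversed order. So $\Gamma$ permutes the multiset of the
$I_\sigma$, and $\Phi$ is $\Gamma$-invariant. Clearly $\Phi\geq0$. A cell is
determined by its necklace \cite[Theorem~17.1]{Pos}. So some $\Delta_{I_\sigma}$
vanishes at each point of $\overline{S_f}\setminus S_f$, and $\Phi$ is proper.

Take a reduced plabic graph $G$ for $S_f$. By \cite[Theorem~12.7]{Pos}, $\Mes_G$
is a Nash diffeomorphism onto $S_f$ from the positive weights modulo gauge
transformations. Use the logarithms of the weights as coordinates. In a reduced
graph, each $I_\sigma$ equals $I_P$ for exactly one matching $P$
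\cite[Proposition~5.13]{MS}. Hence, by~\eqref{eq:meas}, $\Phi$ differs from
$\log\sum_P\xi_P$ by a linear function. The Hessian of $\log\sum_P\xi_P$ is
positive semidefinite. It vanishes only in directions along which all the
$\xi_P$ scale by a common factor, and there are no such directions because
$\Mes_G$ is injective. Thus $\Phi$ has exactly one critical point $V_0$, which
is a nondegenerate minimum. By uniqueness, $V_0\in S_f^\Gamma$.

The fixed set $S_f^\Gamma$ is a closed submanifold of $S_f$. The gradient of
$\Phi$ in a $\Gamma$-invariant metric is tangent to it. So $V_0$ is the only
critical point of $\Phi$ on $S_f^\Gamma$. Since $\Phi$ attains a minimum on each
component, $S_f^\Gamma$ is connected. If it is a point, we are done. Otherwise
consider the Nash function $e^{2n\Phi}$ on $S_f^\Gamma$. Its small sublevel sets
are convex bodies in a Nash chart at $V_0$, so they are semialgebraic balls.
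Away from $V_0$, it is a proper Nash submersion onto an open half-line. By a
theorem of Coste--Shiota~\cite{CS}, such a submersion is Nash trivial. Therefore
$S_f^\Gamma$ is a ball with a half-open collar attached, and it is $\cong\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
A symmetry that fixes a point of $Gr_{kn}^\tnn$ fixes its Pl\"ucker vector,
because it preserves the sum of the coordinates. So
$(Gr_{kn}^\tnn)^\Gamma=Gr_{kn}^\tnn\cap\PP(H)$ with $H=\Lambda^\Gamma$. By
Lemma~\ref{lem:cell}, this set meets $S_f$ exactly when $f$ is fixed, and then
the intersection is a cell. In particular, it meets the top cell. It remains to
find the sets of descents required by Corollary~\ref{cor:section}.

The group $\Sym_{kn}$ permutes the generators by conjugation. The basic rotation
sends $E_i$ to $E_{i+1}$ and $F_i$ to $F_{i+1}$. The reflection $j\mapsto-j$
interchanges $E_i$ and $F_{-i-1}$. Duality interchanges $E_i$ and $F_i$. If $f$
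is $\Gamma$-fixed, then so is the set of moves under which $\M_f$ is closed.
Hence the descents of $f$ form a union of $\Gamma$-orbits.

Let $g$ be a fixed element other than the top one. It has a descent; let $J$ be
the $\Gamma$-orbit of this descent. Then $J$ consists of descents of $g$, and
each fixed $f$ has all or none of $J$ as descents. The operator $T_J$ commutes
with $\Gamma$, so it preserves $H$.

Finally, we check that $J$ is admissible. An affine permutation cannot be
decreasing, so $J_E$ and $J_F$ are proper subsets of $\Z/n\Z$. Let
$\Gamma_0\subseteq\Gamma$ be the subgroup that maps $E$'s to $E$'s. Identify the
index $i$ with the side $\{i,i+1\}$ of the $n$-gon. Then $\Gamma_0$ acts on the
indices by symmetries of the $n$-gon, in the same way for the $E_i$ and for the
$F_i$. Each of $J_E$ and $J_F$ is empty or a $\Gamma_0$-orbit, so they are
disjoint or equal. Since $\Gamma_0$ is transitive on $J_E$, all blocks have the
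same size. This size is at most $3$, because a symmetry cannot take an end side
of a block to an inner side.
\end{proof}

\begin{remark}
Theorem~\ref{th:main} gives a homeomorphism with an order complex for each
$\Gamma$ separately. One would like a single $\Sym_{kn}$-equivariant
homeomorphism between $Gr_{kn}^\tnn$ and the order complex of $CB_{kn}$. We have
not proved that one exists. Our induction would require a version of
Lemma~\ref{lem:slice}(1) that cancels a factor on which the group acts
nontrivially.
\end{remark}

\section{Electrical networks and the Ising model}
\label{sec:electrical}

In this section we apply Corollary~\ref{cor:section} to
$\EE_n\subset Gr_{n-1,2n}^\tnn$. We need the following results of
Lam~\cite[Sections~4--5]{Lam2}, which build on~\cite{CIM}.
\begin{enumerate}
\item $\EE_n$ is the intersection of $Gr_{n-1,2n}^\tnn$ with a linear subspace.
\item $\EE_n$ meets $S_f$ if and only if $f=f_\tau$ for a matching $\tau$. The
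conductances of a critical network define a rational map $\R_{>0}^d\to\EE_\tau$,
which is a homeomorphism.
\item For $i\in\Z/2n\Z$ and $t>0$, the operator $(1+tE_i)(1+tF_{i-1})$ maps
$\EE_n$ into itself. It adjoins a boundary spike or a boundary edge to a
network.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:electrical}]
Let $H$ be the span of the Pl\"ucker vectors of the points of $\EE_n$. By (1),
$\EE_n=Gr_{n-1,2n}^\tnn\cap\PP(H)$. By (2), each $\EE_\tau$ is a cell, and the
matching $\tau(i)=i+n$ gives the top cell. The set $J=\{E_i,F_{i-1}\}$ is
admissible of type (a). Differentiating (3) at $t=0$ gives $T_JH\subseteq H$.

Since $\tau$ is an involution, $g_\tau^{-1}(j)=g_\tau(j)-2n$. Hence
$f_\tau^{-1}(j-1)=g_\tau(j)-2n$. So each of $E_i$ and $F_{i-1}$ is a descent of
$f_\tau$ if and only if $g_\tau(i)>g_\tau(i+1)$. Thus $J$ is compatible with
$H$. Every $f_\tau$ other than the top one has a descent $E_i$, and
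Corollary~\ref{cor:section} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ising}]
Duality acts on $CB_{n,2n}$ by $f\mapsto f^{-1}+2n$, and its fixed elements are
the $g_\tau$. The map $g\mapsto g-1$ preserves the affine Bruhat order. By
Theorem~\ref{th:main} and Corollary~\ref{cor:section}, the correspondence
$g_\tau\mapsto f_\tau$ is therefore an isomorphism between the closure posets of
the two spaces. Both decompositions are PL regular, so both spaces are $\cong$
the order complex of this poset.
\end{proof}

Our homeomorphism depends on choices. We make no claim that it is natural, as
asked in \cite[Question~9.2]{GP}.

\section{The inverse problem for degenerate networks}
\label{sec:fibers}

In this section we prove Theorem~\ref{th:fibers} and its analogue for Chevalley
generators. We use the notation of Section~\ref{ssec:degenerate}. The first step
restates Postnikov's solution of the inverse boundary problem.

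\begin{lemma}
\label{lem:bundle}
The map $\Mes_K:X_K^\circ\to S_K$ is Nash isomorphic to the projection
$S_K\times\R^m\to S_K$, for some $m\geq0$.
\end{lemma}

\begin{proof}
By \cite[Lemmas~12.2 and~13.6]{Pos}, moves and reductions take $K$ to a reduced
graph without changing the boundary measurements. A move is an invertible
subtraction-free change of the face weights. A reduction forgets some
coordinates after a change of this kind. Namely, the parallel edge reduction
forgets the weight of the bigon, and the leaf reduction remembers only the
product of the weights of the merged faces. For a reduced graph, the boundary
measurement map is a Nash diffeomorphism \cite[Theorem~12.7]{Pos}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fibers}]
Let $\FF=\mu_G^{-1}(V)$, and let $S$ be the cell containing $V$. By
Lemma~\ref{lem:bundle}, $\FF\cap X_K^\circ$ is nonempty exactly when $S_K=S$,
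and then it is a cell of the stated dimension. Fix such a subgraph $K$, and put
$$
(Z,Z^\circ)=(\FF\cap X_K,\ \FF\cap X_K^\circ).
$$
We claim that every $z\in Z$ is regular. By Lemma~\ref{lem:ball}, this implies
that $Z$ is a ball with interior $Z^\circ$, which gives PL regularity and the
closure order.

Let $z\in X_{K_0}^\circ$, so that $K_0\subseteq K$ and $S_{K_0}=S$. Let
$U\subseteq X_K$ be the open set where $\xi_P>0$ for all matchings
$P\subseteq K_0$. It is the union of the strata $X_{K'}^\circ$ with
$K_0\subseteq K'\subseteq K$. For these, $\M_{K_0}\subseteq\M_{K'}\subseteq\M_K$,
so $\mu_G(U)\subseteq S$.

The torus of positive edge weights acts on $X_K$. Choose a subtorus $\TT$, given
by monomial equations, that acts simply transitively on $X_{K_0}^\circ$. Let $N$
be the set of points of $U$ with $\xi_P=1$ for all $P\subseteq K_0$. The
remaining coordinates embed $N$ in some $\R^l$. The action gives a semialgebraic
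homeomorphism $\TT\times N\to U$. It identifies $\TT\times\{0\}$ with
$X_{K_0}^\circ$, and $\TT\times N^\circ$ with $X_K^\circ$, where
$N^\circ=N\cap X_K^\circ$. Since $X_K$ is $\cong$ a polytope with interior
$X_K^\circ$, all points of $(N,N^\circ)$ are regular, by Lemma~\ref{lem:slice}.

Formula~\eqref{eq:meas} extends $\mu_G$ to a Nash map from a neighborhood of $z$
in $\TT\times\R^l$ to $\PP(\Lambda)$. Compose it with a Nash retraction of a
neighborhood of $V$ onto $S$. We get a Nash map $\tilde\mu$ to $S$ that agrees
with $\mu_G$ on $U$ near $z$. Its restriction to $\TT\times\{0\}$ is a
submersion, by Lemma~\ref{lem:bundle}. By the implicit function theorem,
$\tilde\mu^{-1}(V)$ is Nash diffeomorphic near $z$ to an open set in
$\R^m\times\R^l$, by a map that preserves the $\R^l$-coordinate. So near $z$ the
pair $(Z,Z^\circ)$ is $\cong(\R^m\times N,\R^m\times N^\circ)$, and $z$ is
regular.

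It remains to prove that $\FF$ is contractible. We may delete the edges of $G$
that lie in no matching, so that $X_G$ is a ball with interior $X_G^\circ$. The
polyhedron $\FF$ is a retract of some neighborhood in $X_G$. Since $X_G$ is
compact, this neighborhood contains $\mu_G^{-1}(\Omega)$ for every sufficiently
small open neighborhood $\Omega$ of $V$ in $\overline{S_G}$. By
Theorem~\ref{th:main}, we can choose $\Omega$ so that $\Omega\cap S_G$ is
contractible. The set $\mu_G^{-1}(\Omega)$ is a manifold with boundary, so it is
homotopy equivalent to its interior $\mu_G^{-1}(\Omega)\cap X_G^\circ$. By
Lemma~\ref{lem:bundle}, this interior is $(\Omega\cap S_G)\times\R^m$ for some
$m$. Thus $\FF$ is a retract of a contractible space.
\end{proof}

Now let $x_i(t)$ be the Chevalley one-parameter subgroups in the unipotent
radical of a Borel subgroup of a split reductive group over $\R$. For a word
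$Q=(i_1,\dots,i_d)$, not necessarily reduced, define a map on $\R_{\geq0}^d$ by
$$
f_Q(t_1,\dots,t_d)=x_{i_1}(t_1)\cdots x_{i_d}(t_d).
$$
For $K\subseteq[d]$, let $\R_{>0}^K$ be the face where exactly the coordinates
in $K$ are positive. Lusztig~\cite{Lus} showed that its image is a cell $U(w)$,
where $w$ is the Demazure product of the subword in the positions $K$, and that
different $w$ give disjoint cells. Davis, Hersh, and Miller proved that the
faces cut each nonempty fiber of $f_Q$ into cells, and that the closure poset of
these cells is contractible \cite[Theorems~A and~B]{DHM}. The next theorem
establishes their Conjectures~C and~D.

\begin{theorem}
\label{th:DHM}
The faces of $\R_{\geq0}^d$ cut out a PL regular cell decomposition of each
nonempty fiber of $f_Q$, and the fiber is contractible.
\end{theorem}

\begin{proof}
Fibers are compact, because the image of a point determines $t_1+\dots+t_d$.
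Any word can be made reduced by braid moves and by the replacements
$(i,i)\to(i)$. Braid moves are invertible subtraction-free changes of the
positive parameters, and a reduced word gives a Nash diffeomorphism onto $U(w)$;
see \cite{Lus, BZ}. Also, $x_i(a)x_i(b)=x_i(a+b)$. So Lemma~\ref{lem:bundle}
holds for each map $\R_{>0}^K\to U(w)$.

Demazure products of subwords are monotone in the Bruhat order. So if
$K_0\subseteq K$ have the same product, then so does every set between them. The
regularity argument in the previous proof now applies to the polynomial map
$f_Q$, with $\TT=\R_{>0}^{K_0}$ and $N=\R_{\geq0}^{K\setminus K_0}$. Hence the
fiber is PL regular. It is homeomorphic to the order complex of its closure
poset, which is contractible by \cite[Theorem~B]{DHM}.
\end{proof}

\end{document}
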